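\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\cx}{\mathbb{C}}
\newcommand{\rl}{\mathbb{R}}
\newcommand{\sph}{\widehat{\mathbb{C}}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ol}{\overline}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\title[Boundaries of holomorphic chains]{Boundaries of holomorphic chains and planes tangent to a convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

\subsection{Boundaries and their slices}
The complex Plateau problem asks which compact oriented submanifolds $\Gamma\subset\cx^N$ of dimension $2n-1$ bound a holomorphic $n$-chain with bounded support. For $n=1$ the answer, which goes back to Wermer \cite{Wer58}, is the {\em moment condition}: $\int_\Gamma\eta=0$ for every holomorphic $1$-form $\eta$ on $\cx^N$. For $n\geq2$ and $\Gamma$ of class $\mathcal C^1$, Harvey and Lawson \cite{HL75} proved that $\Gamma$ bounds if and only if it is {\em maximally complex}, i.e., each tangent space contains a complex subspace of dimension $n-1$. A complex plane of codimension $n-1$ transverse to $\Gamma$ cuts out a curve, and it is natural to ask on how many such curves the moment condition must be checked.

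Dolbeault and Henkin \cite{DH97} studied the boundary problem by slicing, and Dinh \cite{Din99a} answered a question of theirs with a theorem of Morera type. Families of planes that form only a real hypersurface in the Grassmannian are harder to use. For these, Dinh \cite{Din99b} obtained a positive result, in projective space, when the slices are nowhere real analytic. This leaves open the case of a general $\Gamma$, and excludes every real analytic one.

For graphs, the question becomes one about holomorphic extension of a function from the boundary of a domain $\Omega$. It suffices to test extension along all complex lines \cite{Sto77}, or along those that meet an open set \cite{AS91}. On the ball, the lines tangent to a smaller concentric ball suffice \cite{NR76}. Globevnik and Stout \cite{GS91} conjectured the same for the lines tangent to $D$, for any convex $D\Subset\Omega$ with $\Omega$ convex. The conjecture is stated for $\mathcal C^2$ boundaries in \cite{Din99b}, and is recorded without convexity in \cite{Agr14}. Dinh \cite{Din99a} treated $\mathcal C^1$ functions under a non-analyticity hypothesis on the slices. Agranovsky \cite{Agr07} treated real analytic functions on real analytic strictly convex domains. Baracco, Tumanov and Zampieri \cite{BTZ07} proved the analogue for extremal discs, which are lines when $\Omega$ is a ball.

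In this paper we solve the boundary problem for the planes tangent to a convex domain, with no assumption on the shape of $\Gamma$ or on its slices. The same method solves the extension problem for domains $\Omega$ that need not be convex or pseudoconvex.

\subsection{Main Results}
Let $D\subset\cx^N$ be a bounded convex domain, with no smoothness assumed. An affine complex subspace is {\em tangent} to $D$ if it meets $\ol D$ but not $D$.

\begin{thm}\label{thm-chain}
Let $2\leq n\leq N$, and let $\Gamma\subset\cx^N$ be a compact oriented $\mathcal C^2$ submanifold without boundary, of dimension $2n-1$. Let $D$ be a bounded convex domain with $\ol D\cap\Gamma=\emptyset$. Then $\Gamma$ bounds a holomorphic $n$-chain if and only if $\Gamma\cap\Lambda$ satisfies the moment condition for every complex plane $\Lambda$ of codimension $n-1$ that is tangent to $D$ and transverse to $\Gamma$.
\end{thm}

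We say that $f\in\mathcal C(b\Omega)$ {\em extends along} a complex line $\ell$ if $f|_{\ell\cap b\Omega}$ has a continuous extension to $\ell\cap\ol\Omega$ that is holomorphic on $\ell\cap\Omega$.

\begin{thm}\label{thm-function}
Let $n\geq2$, let $\Omega\subset\cx^n$ be a bounded domain with connected $\mathcal C^2$ boundary, and let $D$ be a bounded convex domain with $\ol D\cap b\Omega=\emptyset$. Suppose that $f\in\mathcal C(b\Omega)$ extends along every complex line tangent to $D$ and transverse to $b\Omega$. Then $f$ has a continuous extension to $\ol\Omega$ that is holomorphic on $\Omega$.
\end{thm}

The domain $D$ may be arbitrarily small, and may lie on either side of $b\Omega$. The special case of a convex $\Omega\Supset D$ is the Globevnik--Stout conjecture as stated in \cite{Din99b}. We do not treat nonconvex $D$. It matters that $D$ is open: on the unit sphere of $\cx^2$, the function $z^2/\bar z$ extends along all lines that meet the disc $\{z=0,\ |w|<1\}$, but it does not extend to the ball \cite{Glo12}.

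We use boundary currents as in the work of Chakrabarti and Shafikov \cite{CS17} on product domains. They obtain a boundary value by extending a function by zero and applying $\dbar$. The result splits into currents on the faces, which satisfy a relation along the edges. Conversely, they recover the function from these currents, after using Weinstock's orthogonality condition \cite{Wei69} to solve $\dbar$ with compact support in one factor.

A similar structure appears on the space of pairs (point, complex line through the point) in $\cx^2$. This space carries two commuting Cauchy--Riemann operators, one along lines and one along pencils. One face lies over $\Gamma$, and the other consists of the tangent lines. The moment condition supplies the current on the second face. In Section~\ref{sec-currents} we prove the edge relation and recover a function $W$ on the lines that {\em meet} $D$. Its derivative along the pencils is bianalytic on each line, and Sections~\ref{sec-plane} and~\ref{sec-proofs} show that this derivative vanishes.

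Other ideas are borrowed as well. The use of Cauchy integrals in the fibers goes back to Lewy, and was brought to such problems by Tumanov \cite{Tum07}. Equation \eqref{eq-john} is a complex form of F.~John's equation for line integrals. Lemma~\ref{lem-sums} is the rationality argument of \cite{Wer58,HL75}. The quotients $B/A$ in Section~\ref{sec-plane} are essentially Schwarz functions, the objects that Dinh's hypothesis rules out.

\section{Planes tangent to a convex domain}

\subsection{Notation and standard facts}
We write $\Hh^s$ for Hausdorff measure and $dA$ for area. A function $\phi$ of one variable is {\em bianalytic} if $\partial_{\bar z}^2\phi=0$. We use the following results.
\begin{enumerate}
\item (Fatou, Lusin--Privalov \cite{Gol69}.) On a Jordan domain with rectifiable boundary, a bounded holomorphic function has nontangential limits almost everywhere. A holomorphic function with nontangential limit $0$ on a set of positive length vanishes identically.
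\item (Plemelj--Privalov \cite{Gol69}.) The Cauchy integral of a continuous density on a $\mathcal C^2$ arc has nontangential limits almost everywhere on both sides, and its jump is the density. For $\mathcal C^1$ densities it is continuous up to each side, and depends continuously on the data.
\item (Painlev\'e, see \cite[Chapter 6]{Tol14}.) If $H$ is bounded and holomorphic off a compact set $K$ of finite length, then $\partial_{\bar z}H$ is a measure, absolutely continuous with respect to $\Hh^1|_K$.
\item (Helgason \cite[Chapter I]{Hel11}.) If a smooth compactly supported function has integral zero on every real hyperplane disjoint from a compact convex set, then it is supported in that set.
\item (Eilenberg \cite[2.10.25]{Fed69}.) If $Z\subset\rl^k\times\rl^l$ and $\Hh^{k+s}(Z)=0$, then the slice of $Z$ over almost every point of $\rl^k$ is $\Hh^s$-null.
\end{enumerate}

Almost every complex plane of codimension $c\geq1$ is transverse to a given compact $\mathcal C^2$ submanifold of $\cx^N$. To see this, consider the triples $(x,\xi,\Lambda)$, where $\xi$ is complex linear, $\re\xi$ is a unit conormal at $x$, and $x\in\Lambda\subset x+\ker\xi$. They form a $\mathcal C^1$ manifold that maps onto the set of nontransverse planes. Its dimension, $2N-1+2(c-1)(N-c)$, is one less than that of the space of planes.

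In $\cx^2$ we write $p=(z,w)$. For $t\in\sph=\cx\cup\{\infty\}$ put
\[
\ell(p,t)=p+\cx(1,\bar t),\qquad \ell(p,\infty)=p+\cx(0,1).
\]
For finite $t$ let $b=w-\bar tz$. Then $(b,t)$ are coordinates on the space of lines, and $z$ is a coordinate on each line. In the coordinates $(z,b,t)$, the operator
\[
L_t=\partial_{\bar z}+t\,\partial_{\bar w}
\]
becomes $\partial_{\bar z}$, and differentiation in $\bar t$ at fixed $p$ becomes $\partial_{\bar t}-z\partial_b$.

\subsection{The cone property}
Fix a ball $B(y_0,r)\subset D$. Let $A,\dot A$ be complex affine functions with linear parts $\xi\neq0$ and $\dot\xi$. Suppose that $A(y)=0$ for some $y\in\ol D$, and that for some $\lambda>0$
\begin{equation}\label{eq-cone}
|\dot A(y)+\lambda A(y_0)|\leq\tfrac12\lambda r|\xi|.
\end{equation}
Then $A+s\dot A$ has a zero in $D$ for $0<s<s_0$, where $s_0$ depends only on $D$, $r$, and upper bounds for $\lambda$ and $|\dot\xi|/|\xi|$. Indeed, the ball of radius $\lambda sr$ about $y_s=y+\lambda s(y_0-y)$ lies in $D$, and
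\[
|(A+s\dot A)(y_s)|\leq\lambda s\left(\tfrac12r|\xi|+s|\dot\xi|\operatorname{diam}D\right)<\lambda sr|\xi+s\dot\xi|.
\]

For $D\subset\cx^2$, let $\chi$ be the characteristic function of the set of lines meeting $D$. Put $\chi_p(t)=\chi(\ell(p,t))$ and $E_p=\{\chi_p=1\}\subset\sph$.

\begin{lem}\label{lem-bv}
The function $\chi$ has locally bounded variation, and $|\nabla\chi|$ is dominated by $\Hh^3$ restricted to the tangent lines. The perimeter of $E_p$ is bounded for $p$ in a bounded set.
\end{lem}

\begin{proof}
Suppose that every point of an open set in $\rl^k$ is the vertex of a truncated open cone of fixed shape contained in the set. The same then holds at boundary points. In a bounded region, divide the boundary into a bounded number of pieces of small diameter on which the axes are nearly parallel. No point of a piece lies in the cone of another, so each piece lies in a Lipschitz graph. This bounds the $\Hh^{k-1}$ measure of the boundary, which dominates the perimeter measure.

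By symmetry we may work in $|t|\leq2$, with $A=w-\bar tz-b$. For the first assertion, use \eqref{eq-cone} with $\lambda=1$ and $\dot A$ near the constant $-A(y_0)$. For the second, we may assume $p\notin D$. Given $t\in E_p$, choose $y\in\ell(p,t)\cap D$ and $\lambda=|y-p|$. A variation $\dot t$ at fixed $p$ gives $\dot A(y)=-\ol{\dot t}\,(z(y)-z(p))$, and $|z(y)-z(p)|=\lambda/|\xi|$. Hence \eqref{eq-cone} holds for $\dot t$ in a disc with bounded center and radius at least $r/2$.
\end{proof}

\subsection{General position}
Let $M\subset\cx^N$ be a compact oriented $3$-manifold of class $\mathcal C^2$, disjoint from $\ol D$. For a linear surjection $\pi=(z,w):\cx^N\to\cx^2$, put $D_\pi=\pi(D)$ and $M_\ell=M\cap\pi^{-1}(\ell)$. Call $\ell$ {\em transverse} if $\pi^{-1}(\ell)$ is transverse to $M$. For a nonvertical line $\ell$ meeting $D_\pi$, put
\[
\Delta=z(\ell\cap D_\pi),\qquad X=z(M_\ell).
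\]
Call such a line {\em regular} if it is transverse, $z|_{M_\ell}$ is an immersion with finitely many multiple points, and $X\cap b\Delta$ has length zero.

\begin{lem}\label{lem-generic}
For almost every $\pi$, the following hold.
\begin{enumerate}
\item[(i)] $\Hh^3$-almost every line tangent to $D_\pi$ is transverse.
\item[(ii)] Almost every line meeting $D_\pi$ is regular.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\mathcal T\subset\cx^{N+1}$ be the set of affine functions that define a hyperplane tangent to $D$. The functions that define nontransverse hyperplanes form the image of the $\mathcal C^1$ map
\[
\mathcal G(x,\xi,\theta)=e^{i\theta}\xi(\,\cdot-x),
\]
where $\re\xi$ is a nonzero conormal of $M$ at $x$. Its source has dimension $2N+1$. Every $\dot A$ in the image of $d\mathcal G$ satisfies $\re(e^{-i\theta}\dot A(x))=0$. So where $d\mathcal G$ is injective, its image contains every $\dot A$ with $\dot A(x)=0$.

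Suppose that $d\mathcal G$ is injective at a density point of $\mathcal G^{-1}(\mathcal T)$, with image $A\in\mathcal T$. For each such $\dot A$ there are then elements $A+s\dot A+o(s)$ of $\mathcal T$ with $s\downarrow0$. But $A$ vanishes at some $y\in\ol D$, and $y\neq x$, so we may prescribe $\dot A(y)=-A(y_0)$. This contradicts the consequence of \eqref{eq-cone}. By the area formula, the nontransverse part of $\mathcal T$ is $\Hh^{2N+1}$-null. Pulling back by the submersion $(\pi,b,t)\mapsto w-\bar tz-b$ and slicing over $\pi$ gives (i).

(ii) By Fubini's theorem, it suffices to fix a transverse hyperplane $H$ meeting $D$ and to vary the linear function $z$. The pairs $(x,z)$ for which $z$ annihilates the tangent of $M\cap H$ at $x$ form a $\mathcal C^1$ manifold of dimension $2N-1$. So almost every $z$ is an immersion on $M\cap H$. The triples $(x,x',z)$ with $x\neq x'$ and $z(x)=z(x')$ form a manifold of dimension $2N$. By Sard's theorem the double points are isolated for almost every $z$, and they cannot approach the diagonal. So they are finite in number.

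Finally, fix $x\in M\cap H$. We have $z(x)\in b\Delta$ exactly when the hyperplane $\{z=z(x)\}$ of $H$ is tangent to $D\cap H$. By \eqref{eq-cone}, the set of such $z$ has no density point, and so is null. Another application of Fubini's theorem finishes the proof.
\end{proof}

\section{Boundary currents on the space of pointed lines}\label{sec-currents}

\subsection{The two faces}
Fix $M,D,\pi$ satisfying the conclusions of Lemma~\ref{lem-generic}. From now on $\chi$, $E_p$ and tangency of lines refer to $D_\pi$. For $h\in\mathcal C(M)$, define measures $\gamma_t=\gamma'+t\gamma''$ on $\cx^2$ by
\begin{equation}\label{eq-gamma}
\begin{split}
\langle\gamma_t,\varphi\rangle&=-\frac14\int_Mh\,(\varphi\circ\pi)\,dz\wedge dw\wedge(d\bar w-t\,d\bar z)\\
&=-\frac1{2i}\int_\cx\Big(\int_{M_\ell}h\,(\varphi\circ\pi)\,dz\Big)dA(b).
\end{split}
\end{equation}
Here $\ell$ has coordinates $(b,t)$, and $M_\ell$ is oriented as a fiber of $b$. The {\em boundary current} of $h$ is $\gamma=\gamma'd\bar z+\gamma''d\bar w$. When $M=b\Omega\subset\cx^2$ and $\pi$ is the identity, $\gamma=h\,\dbar\mathbf 1_\Omega$. Let
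\[
g=\partial_{\bar z}\gamma''-\partial_{\bar w}\gamma'
\]
be the coefficient of $\dbar\gamma$. If $h\in\mathcal C^1(M)$, then by Stokes' theorem $g$ is a nonzero constant times the direct image of the measure $dh\wedge dz\wedge dw|_M$.

On a transverse line $\ell$, consider the Cauchy integral
\[
u_\ell(\zeta)=\frac1{2\pi i}\int_{M_\ell}\frac{h\,dz}{z-\zeta}.
\]
It does not depend on the affine coordinate on $\ell$, and its $\dbar$-derivative is the slice of $\gamma_t$ in \eqref{eq-gamma}. Call $h$ {\em admissible} if $\int_{M_\ell}h\,\pi^*\eta=0$ for every holomorphic $1$-form $\eta$ on $\cx^2$ and every transverse tangent line $\ell$. For those lines $u_\ell$ then vanishes outside any ball of $\cx^2$ containing $\pi(M)$. Let $u(p,t)$ be the value of $u_{\ell(p,t)}$ at $p$ when the line is transverse and tangent and $p\notin\pi(M)$. Set $u=0$ otherwise.

By Lemma~\ref{lem-bv}, the boundary of the current of integration on $E_p$ has finite mass. We denote its action by $\int_{bE_p}$. It is carried by the tangent directions at $p$, and vanishes for $p\in D_\pi$. Let $\mathsf m_h(p)$ be the integral of $|u(p,\cdot)|$ against its mass measure in the spherical metric.

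\subsection{The edge relation}
The currents on the two faces are $\chi\gamma_t$ and $u\,\partial_{\bar t}\chi_p$. The next result says that $L_t(u\,\partial_{\bar t}\chi_p)=\partial_{\bar t}(\chi\gamma_t)$.

\begin{prop}\label{prop-edge}
If $h$ is admissible, then $\|\mathsf m_h\|_{L^1(\cx^2)}\leq C\|h\|_\infty$, with $C$ independent of $h$. If $\eta$ and $t\eta$ are smooth $(1,0)$-forms on $\sph$, then as distributions in $p$,
\begin{equation}\label{eq-edge}
\partial_{\bar z}\int_{bE_p}u\eta+\partial_{\bar w}\int_{bE_p}u\,t\eta
=\gamma'\int_{bE_p}\eta+\gamma''\int_{bE_p}t\eta.
\end{equation}
\end{prop}

\begin{proof}
A partition of unity and the interchange of $z$ and $w$ reduce both claims to the region $|t|<2$. There $\int_{bE_p}\varphi\,dt=-2i\int\varphi\,d(\partial_{\bar t}\chi_p)$. On the space of lines put $\sigma=|\nabla\chi|$, and write $\partial_{\bar t}\chi=\nu_1\sigma$ and $\partial_b\chi=\nu_2\sigma$. The function $\nu=\nu_1-z\nu_2$ is holomorphic on each line. On $M$, write $\frac i2dz\wedge db\wedge d\bar b=J(x,t)\,dv(x)$ for fixed $t$, where $dv$ is the volume form. We claim that
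\begin{align}
\int_{\cx^2}\int\Theta\,d(\partial_{\bar t}\chi_p)\,dV(p)&=\int\Big(\int_\ell\Theta\nu\,dA(z)\Big)d\sigma(\ell),\label{eq-f1}\\
\int_M\int\Theta J\,d(\partial_{\bar t}\chi_{\pi(x)})\,dv(x)&=\int\Big(\int_{M_\ell}\Theta\nu\,dz\Big)d\sigma(\ell).\label{eq-f2}
\end{align}
For a smooth function in place of $\chi$, these follow from the chain rule and Fubini's theorem. Mollify $\chi$ in $(b,t)$, integrate by parts in $t$ on the left, and pass to the limit. This proves \eqref{eq-f1} for test functions. It also proves \eqref{eq-f2} for test functions supported in $\{J\neq0\}$, since $(x,t)\mapsto(b,t)$ is a submersion there.

Neither side of \eqref{eq-f2} charges $\{J=0\}$. For the right side, this holds because $\sigma$-almost every line is transverse, and on such a line $J=0$ implies $dz|_{M_\ell}=0$. Thus both formulas are identities of measures, and they also hold for the total variations.

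For $\sigma$-almost every $\ell$, the function $\nu u_\ell$ is supported in a fixed disc. It is therefore the Cauchy transform of its $\dbar$-derivative, so
\[
\int_\ell|\nu u_\ell|\,dA\leq C\int_{M_\ell}|h\nu|\,|dz|.
\]
Integrating in $\sigma$ and using \eqref{eq-f1}, \eqref{eq-f2} and Lemma~\ref{lem-bv}, we obtain the bound for $\mathsf m_h$. Next, for a test function $\Theta(p,t)$,
\[
\int_\ell(L_t\Theta)\,\nu u_\ell\,dA=\frac1{2i}\int_{M_\ell}\Theta\nu h\,dz.
\]
Integrate this in $\sigma$, with $\Theta(p,t)\,dt=\varphi(p)\eta$. By \eqref{eq-f1} and \eqref{eq-f2}, the result is \eqref{eq-edge} tested against $\varphi$.
\end{proof}

For $a\in\cx$, let $\Oo_a$ be the open set of $p$ for which $\ell(p,a)$ is not tangent. The function $\chi^a(p)=\chi_p(a)$ is locally constant there. For a rational function $R(t)=O(t^{-2})$, put
\[
\Pp[R](p)=\frac1{2\pi i}\int_{bE_p}u(p,t)R(t)\,dt.
\]
This is locally integrable on the intersection of the sets $\Oo_e$, where $e$ runs over the poles of $R$. If $R=O(t^{-3})$, we cut off $R$ near its poles and apply \eqref{eq-edge} locally in $p$. The residue theorem gives, for any $a\in\cx$,
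\begin{equation}\label{eq-res}
L_a\Pp[R]+\partial_{\bar w}\Pp[(t-a)R]=\sum_e\chi^e\operatorname{Res}_{t=e}\big(R(t)\gamma_t\big).
\end{equation}

\subsection{Recovering a function from the faces}
Define
\[
\Phi(p,a)=\Pp[(t-a)^{-2}](p).
\]
Where $\mathsf m_h(p)<\infty$, this is holomorphic in $a$ away from the tangent directions. It vanishes for $p\in D_\pi$ and for large $p$. Let
\[
\mathcal U=\{(p,a)\in\cx^2\times\cx:\ p\notin\ol{D}_\pi,\ a\in E_p\}.
\]

\begin{prop}\label{prop-W}
For admissible $h$ there is a locally integrable function $W$ on $\mathcal U$, vanishing for large $p$, with the following properties.
\begin{enumerate}
\item[(i)] For almost every $p$, the function $W(p,\cdot)$ is holomorphic, $\partial_aW=\Phi$, and $|W(p,a)|\leq C(p,a)\,\mathsf m_h(p)$, with $C(p,a)$ independent of $h$.
\item[(ii)] For each $a$, we have $L_aW=\gamma_a$ and $L_a^2\Phi=g$ on $\{p:(p,a)\in\mathcal U\}$.
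\end{enumerate}
\end{prop}

\begin{proof}
For $a\neq c$ let $Y=\Pp[(t-a)^{-1}(t-c)^{-1}]$. Apply \eqref{eq-res} to
\[
R=\frac{a-c}{(t-a)^2(t-c)}=\frac1{(t-a)^2}-\frac1{(t-a)(t-c)},
\]
and then interchange $a$ and $c$. On $\Oo_a\cap\Oo_c$ this gives
\begin{equation}\label{eq-pair}
\begin{split}
L_a\Phi(\cdot,a)-L_cY&=-\frac{\chi^a-\chi^c}{a-c}\,\gamma_c,\\
L_c\Phi(\cdot,c)-L_aY&=-\frac{\chi^a-\chi^c}{a-c}\,\gamma_a.
\end{split}
\end{equation}
Apply $L_a$ to the first equation and $L_c$ to the second, and subtract. Since $L_c\gamma_a-L_a\gamma_c=(a-c)g$, the distributions $L_a^2\Phi(\cdot,a)-\chi^ag$ agree on overlaps. The sets $\Oo_a$ cover $\cx^2$. So there is one compactly supported distribution $\mu$ such that, for all $a$,
\begin{equation}\label{eq-mu}
L_a^2\Phi(\cdot,a)=\mu+\chi^ag\quad\text{on }\Oo_a.
\end{equation}

Mollify $\mu$ at scale $\epsilon$. By \eqref{eq-mu}, the result has integral zero on every complex line at distance greater than $\epsilon$ from $\ol{D}_\pi$; vertical lines are included by continuity. A real hyperplane is a union of parallel complex lines. By Helgason's theorem, and letting $\epsilon\to0$, we find that $\mu$ is supported in $\ol{D}_\pi$. This proves the second equation in (ii). It also shows that $L_c^2\Phi(\cdot,c)=0$ on the union of the lines of direction $c$ that miss $\ol{D}_\pi$. Having bounded support, $\Phi(\cdot,c)$ vanishes there.

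For $p\notin\ol{D}_\pi$, the directions of the lines through $p$ that miss $\ol{D}_\pi$ form a nonempty connected open set. Indeed, they are the kernels of the elements of the convex cone
\[
\{\xi:\ \re\xi(y-p)>0\text{ for all }y\in\ol{D}_\pi\}.
\]
Choose such a direction $c\neq\infty$, and put
\[
W(p,a)=(a-c)Y=\Pp\Big[\frac1{t-a}-\frac1{t-c}\Big](p).
\]
Its derivative in $c$ is $-\Phi(p,c)$, so for almost every $p$ it is independent of $c$. Property (i) is now immediate. The second equation of \eqref{eq-pair} gives $L_aW=\gamma_a$.
\end{proof}

\subsection{An orthogonality relation}
Every line through a point of $D_\pi$ meets $D_\pi$. This allows us to apply Liouville's theorem on an entire pencil.

\begin{prop}\label{prop-orth}
Let $h$ be admissible. On almost every line meeting $D_\pi$, the restriction $\phi$ of $\Phi$ is integrable and satisfies
\begin{equation}\label{eq-orth}
\int_\cx\frac{\phi(z)\,z^j}{(\bar z-\bar q)^3}\,dA(z)=0,\qquad q\in\Delta,\quad j\geq0.
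\end{equation}
\end{prop}

\begin{proof}
For $R=(t-a)^{-3}$ the residue in \eqref{eq-res} vanishes, since $\gamma_t$ is affine in $t$. Hence
\begin{equation}\label{eq-john}
L_a\partial_a\Phi+2\partial_{\bar w}\Phi=0\quad\text{on }\Oo_a.
\end{equation}
Suppose that $B(y,3\epsilon)\subset D_\pi$. Let $\Psi$ be the mollification of $\Phi$ in $p$ at scale $\epsilon$. It is defined and smooth where $\ell(p,a)$ meets $B(y,\epsilon)$, and it satisfies \eqref{eq-john}. Consider
\[
I(a)=\int_\cx\Psi\big(y+\zeta(1,\bar a),a\big)\,\zeta^j\bar\zeta^{-3}\,dA(\zeta).
\]
The integrand vanishes near $0$ and near $\infty$. By \eqref{eq-john},
\[
\partial_aI=\int(\partial_a\Psi+\bar\zeta\,\partial_{\bar w}\Psi)\,\zeta^j\bar\zeta^{-3}\,dA
=-\frac12\int\partial_{\bar\zeta}\big(\zeta^j\bar\zeta^{-2}\,\partial_a\Psi\big)\,dA=0.
\]

Put $\langle a\rangle=(1+|a|^2)^{1/2}$. If $p$ stays bounded and $\ell(p,a)$ meets $\ol B(y,2\epsilon)$, then $a$ stays at a positive chordal distance from the tangent directions at $p$. On these directions the spherical norm of $(t-a)^{-2}dt$ is thus $O(\langle a\rangle^{-2})$. Consequently $|\Psi|\leq C_\epsilon\langle a\rangle^{-2}$. On the support of the integrand, $|\zeta|$ is comparable to $\langle a\rangle^{-1}$. Therefore $I(a)=O(\langle a\rangle^{-1-j})$, and the antiholomorphic entire function $I$ is zero.

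For fixed $a$, the same integral with $\Phi$ in place of $\Psi$ is a locally integrable function of $y\in D_\pi$. Its mollifications vanish, so it vanishes almost everywhere. Fubini's theorem and continuity in $q$ give \eqref{eq-orth}.
\end{proof}

\section{A uniqueness theorem for bianalytic functions}\label{sec-plane}

Let $\Delta$ and $X$ come from a regular line, and let $G=\cx\setminus(X\cup\ol\Delta)$. A point of $X\setminus\ol\Delta$ that is not multiple will be called {\em simple}. It has small neighborhoods $V$ which $X$ divides into two sides $V^\pm$.

\begin{prop}\label{prop-plane}
Let $\phi_0,\phi_1,\dots$ be bounded functions on $\cx$ that are bianalytic on $G$, vanish on $\Delta$ and near $\infty$, and satisfy \eqref{eq-orth}. Assume the following.
\begin{enumerate}
\item[(a)] On each component of $G$ there is a monic polynomial $\Pi(z,x)$ in $x$, with bounded holomorphic coefficients and discriminant not identically zero. The degrees are bounded independently of the component. Where the roots $x_j$ of $\Pi$ are distinct, $\phi_k=\sum_j\beta_jx_j^k$ for all $k$, with $\beta_j$ independent of $k$.
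\item[(b)] Almost every simple point has a neighborhood $V$ in which
\[
\phi_k=\beta_0^\pm(x_0^\pm)^k+\sum_{j\geq1}\beta_jx_j^k\quad\text{on }V^\pm,
\]
with the roots on each side distinct. For $j\geq1$, $x_j$ is holomorphic and $\beta_j$ is bianalytic on all of $V$. The first term may be absent on either side. Where it is present, $\beta_0^\pm$ tends to zero at $X$.
\item[(c)] Each $\phi_k$ tends to zero at almost every point of $b\Delta$.
\end{enumerate}
Then all the $\phi_k$ vanish on $G$.
\end{prop}

\begin{proof}
By Cramer's rule, the $\beta_j$ are locally bianalytic off the zeros of the discriminant. Call a sheet $x_j$ {\em active} if $\beta_j\not\equiv0$. The number $\kappa$ of active sheets is constant on each component of $G$. Set $\kappa=0$ on $\Delta$. We must show that $\kappa=0$.

For $q\in\Delta$ put $\tau=\bar z-\bar q$, and write $\beta_j=A_j+\tau B_j$ with $A_j,B_j$ holomorphic. Only $A_j$ depends on $q$. Let $\psi_k$ be the convolution of $\phi_k\tau^{-3}$ with $1/(\pi z)$. It is continuous on $\cx$ and real analytic on $G$. By \eqref{eq-orth} it vanishes near $\infty$. Note that
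\begin{equation}\label{eq-square}
\partial_{\bar z}(\beta_j^2\tau^{-2})=-2A_j\beta_j\tau^{-3}.
\end{equation}
We will prove that on each component of $G$, and for all $q\in\Delta$,
\begin{equation}\label{eq-H}
A_j\not\equiv0\text{ on active sheets},\qquad
\psi_k=\sum_{j\text{ active}}\rho_jx_j^k,\qquad
\rho_j=-\frac{\beta_j^2}{2\tau^2A_j}.
\end{equation}
By real analyticity, it suffices to verify this on a nonempty open subset of the component.

\smallskip
{\em Step 1: a consequence of \eqref{eq-H}.} Suppose that \eqref{eq-H} holds on a component. Where the roots are distinct, the $\rho_j$ are locally bounded by Cramer's rule. So at a zero of $A_j$ we have $\beta_j=0$, and hence $B_j=0$. Replacing $q$ by $q'$ replaces $A_j$ by $A_j+(\bar q'-\bar q)B_j$. Since the preceding statement holds for every $q'\in\Delta$, we obtain
\begin{equation}\label{eq-omit}
|A_j|\geq\operatorname{dist}(q,b\Delta)\,|B_j|.
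\end{equation}
In particular $|\rho_j|=\frac12|\beta_j|\,|\tau|^{-2}\,|1+\tau B_j/A_j|\leq C_q|\beta_j|$.

\smallskip
{\em Step 2: proof of \eqref{eq-H}.} On the unbounded component, all $\phi_k$ and $\psi_k$ vanish. Any other component is reached from it by crossing $X$ at finitely many simple points, which we may take as in (b). Assume \eqref{eq-H} on $V^-$, and fix $q$. Moving along $X$ and shrinking $V$, we may assume that $A_j$ has no zero in $V$ for active $j\geq1$. The functions
\[
r_k=\psi_k-\sum_{j\geq1,\ j\text{ active}}\rho_jx_j^k
\]
are continuous on $V$. On $V^-$ they are $O(|\beta_0^-|)$ by Step 1, so they vanish on $X$. On $V^+$, writing $\beta=\beta_0^+$ and $x=x_0^+$, we have $\partial_{\bar z}r_k=\beta x^k\tau^{-3}$ by \eqref{eq-square}. If this sheet is absent or inactive, then $r_k=0$ on $V^+$, and we are done. Otherwise $r_k-x^kr_0$ is holomorphic and vanishes on $X$, so $r_k=x^kr_0$.

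Let $\delta$ denote the distance to $X$. We claim that $r_0=O(\delta)$ on $V^+$, locally. Let $r$ equal $r_0$ on $V^+$ and zero on $V^-$. By Morera's theorem, $r$ is locally a holomorphic function plus the Cauchy transform of a bounded function. Since
\[
\int_\cx\Big|\frac1\zeta-\frac2{\zeta+e}+\frac1{\zeta+2e}\Big|\,dA
=\int_\cx\frac{2|e|^2\,dA}{|\zeta|\,|\zeta+e|\,|\zeta+2e|}=C|e|,
\]
we have $r(z)-2r(z+e)+r(z+2e)=O(|e|)$. Choosing $|e|=O(\delta(z))$ with $z+e,\ z+2e\in V^-$ proves the claim.

Write $\beta=A+\tau B$. The mean value property and Stokes' theorem give
\[
B(z)=\frac1{2\pi is^2}\int_{|\zeta-z|=s}\beta\,d\zeta,\qquad s=\delta(z)/2.
\]
As $\beta\to0$ at $X$, both $B$ and $A$ are $o(1/\delta)$. Thus $\beta^2\tau^{-2}+2Ar_0$ tends to zero at $X$. It is holomorphic by \eqref{eq-square}, so it vanishes on $V^+$. This proves \eqref{eq-H} on $V^+$, and hence on all of $G$.

\smallskip
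{\em Step 3: boundary values.} By \eqref{eq-omit}, the functions
\[
e_{j,q}=-\frac{B_j}{(z-q)A_j}
\]
are holomorphic on the active sheets, with a bound depending only on $q$. Suppose that an active sheet is single valued on a Jordan domain with rectifiable boundary, and that $\beta_j\to0$ nontangentially on a boundary set $K$. We have
\[
\beta_j=A_j\big(1-|z-q|^2e_{j,q}\big).
\]
The second factor has a nontangential limit almost everywhere. At points of $K$ where this limit is nonzero, $A_j\to0$, and such points form a null set because $A_j\not\equiv0$. Hence
\begin{equation}\label{eq-real}
e_{j,q}\to|z-q|^{-2}\quad\text{almost everywhere on }K.
\end{equation}

This applies to the sheets $x_0^\pm$ along $X$ when they are active. It also applies to every active sheet along $b\Delta$. Indeed, the discriminant has a nonzero nontangential limit at almost every point of $b\Delta\setminus X$. Taking unions of truncated cones, we cover almost all of $b\Delta$ by countably many compact sets $K$, each in the boundary of a Lipschitz Jordan subdomain of $G$ on which the discriminant is bounded away from zero. There the sheets are single valued, and $\beta_j\to0$ almost everywhere on $K$ by (c) and Cramer's rule.

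\smallskip
{\em Step 4: conclusion.} Given $q_1,\dots,q_l\in\Delta$ and a polynomial $F$, set
\[
H=\sum_{j\text{ active}}F(e_{j,q_1},\dots,e_{j,q_l})\ \text{ on }G,\qquad H=0\ \text{ on }\Delta.
\]
After removal of isolated singularities, $H$ is bounded and holomorphic off the compact set $(X\setminus\Delta)\cup b\Delta$, and it vanishes near $\infty$. By (b) and \eqref{eq-real}, its jump is almost everywhere the jump of $\kappa$ multiplied by
\[
F^*(z)=F(|z-q_1|^{-2},\dots,|z-q_l|^{-2}).
\]
By Painlev\'e's theorem, $\partial_{\bar z}H=F^*\,\partial_{\bar z}\kappa$ as measures. Since $H$ has compact support, $\partial_{\bar z}\kappa$ annihilates $F^*$. The real functions $|z-q|^{-2}$, $q\in\Delta$, separate the points of $\cx\setminus\Delta$. The Stone--Weierstrass theorem gives $\partial_{\bar z}\kappa=0$, and therefore $\kappa=0$.
\end{proof}

\section{Holomorphic chains and holomorphic extension}\label{sec-proofs}

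\subsection{Power sums}
A sequence $(s_k)_{k\geq0}$ is a {\em power sum} if $s_k=\sum_jm_jx_j^k$ for finitely many distinct $x_j\in\cx$ and nonzero integers $m_j$. This representation is unique. We call $\sum_j|m_j|$ the {\em order}.

\begin{lem}\label{lem-sums}
Let $s_k$ be holomorphic functions on a plane domain, with $\sup_k|s_k|<\infty$ almost everywhere. Suppose that $(s_k)$ is a power sum of order at most $d$, either on a set of positive area, or in the sense of nontangential limits on a set of positive length in a $\mathcal C^1$ boundary arc. Then there is a monic polynomial $\Pi$ with bounded holomorphic coefficients and discriminant not identically zero, such that off the zeros of the discriminant
\[
s_k=\sum_jm_jx_j^k.
\]
Here the $x_j$ are the roots of $\Pi$, $|x_j|\leq1$, the $m_j$ are locally constant nonzero integers, and the order is a constant not exceeding $d$.
\end{lem}

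\begin{proof}
Passing to a subset, we may assume that the sums $d_+$ and $-d_-$ of the positive and negative multiplicities are fixed. Then $s_0\equiv d_+-d_-$. Form the series in $1/x$
\[
R=x^{s_0}\exp\Big(-\sum_{k\geq1}\frac{s_k}{kx^k}\Big).
\]
Its coefficients are polynomials in the $s_k$, and for a power sum it equals $\prod(x-x_j)^{m_j}$. The existence of a nonzero polynomial $Q$ of degree at most $d_-$ such that $QR$ is a polynomial is expressed by the vanishing of minors of a Hankel matrix of these coefficients. The minors vanish identically, by the identity theorem or by the Lusin--Privalov theorem.

Hence $R=P/Q$, with $P,Q$ monic and coprime over the field of meromorphic functions, of degrees at most $d_+$ and $d_-$. Off a discrete set, $\sum_ks_kx^{-k-1}=P'/P-Q'/Q$ has a pole at each root of $PQ$. The series converges for $|x|>1$ at almost every point. So the roots lie in the closed unit disc, and the coefficients of $P,Q$ are bounded and holomorphic. Take for $\Pi$ the product of the distinct monic irreducible factors of $PQ$.
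\end{proof}

For the rest of the paper, $f\in\mathcal C(M)$ is a function all of whose powers are admissible, scaled so that $\|f\|_\infty<1$. Let $W_k,\Phi_k$ correspond to $h=f^k$. By Proposition~\ref{prop-edge}, $\sum_k\mathsf m_{f^k}$ is integrable. Thus for almost every $p$,
\begin{equation}\label{eq-sup}
\sup_k|W_k(p,a)|<\infty\quad\text{for all }a\in E_p\cap\cx.
\end{equation}
The set $E_p\cap\cx$ is connected, since $E_p$ is a continuous image of $D_\pi$.

By Fubini's theorem, a statement true for almost every $(p,a)$ holds almost everywhere on almost every line, and conversely. The equations of Proposition~\ref{prop-W} likewise restrict to almost every line. On such a line, $W_k$ is the Cauchy integral of $f^k$ plus a function holomorphic on $\cx\setminus\ol\Delta$, and $\Phi_k$ is bianalytic on $G$. We always use these representatives.

\begin{lem}\label{lem-inner}
The following holds for almost every line $\ell$ meeting $D_\pi$. If there is a constant $d$ with $|W_k(p,\cdot)|\leq d$ on $E_p\cap\cx$ for almost every $p\in\ell\setminus\ol{D}_\pi$, then $\Phi_k|_\ell$ is bounded and tends to zero at almost every point of $b\Delta$.
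\end{lem}

\begin{proof}
Let $a$ be the direction of $\ell$. For $p$ in a bounded part of $\ell$, the set $E_p$ contains a fixed disc about $a$. So Cauchy's estimate bounds $\Phi_k=\partial_aW_k$.

Outside an $\Hh^3$-null subset of its boundary, $D_\pi$ has a unique supporting real hyperplane. For almost every $\ell$, this is therefore true at almost every point $p_0$ of $\ell\cap bD_\pi$. All complex lines through such a point meet $D_\pi$, except for one, of direction $t_0$. As $p\to p_0$, the sets $E_p$ eventually contain any compact subset of $\cx\setminus\{t_0\}$. Every normal limit of the functions $W_k(p,\cdot)$ is bounded on $\cx\setminus\{t_0\}$, and so is constant. Hence $\Phi_k(p,a)\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-chain}}
The main step concerns a single projection.

\begin{prop}\label{prop-three}
Suppose in addition that $f\in\mathcal C^2(M)$. Then for almost every line $\ell$ meeting $D_\pi$, the form $df\wedge dz\wedge dw|_M$ vanishes at all points of $M_\ell\setminus\pi^{-1}(\ol{D}_\pi)$.
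\end{prop}

\begin{proof}
We apply Proposition~\ref{prop-plane} to $\phi_k=\Phi_{k+1}/(k+1)$. Condition \eqref{eq-orth} is Proposition~\ref{prop-orth}.

\smallskip
{\em The number of sheets.} On almost every line, $W_k$ vanishes on the unbounded component of $G$ and has jump $f^k$ at simple points. By \eqref{eq-sup} and Lemma~\ref{lem-sums}, $(W_k)$ is a power sum on each component. Its order is at most the number of crossings of $X$ needed to reach that component from $\infty$ without meeting $\ol\Delta$.

This number is bounded uniformly for lines near a given regular line. To see this, take $z_0\notin\Delta$. Choose $e$ such that $z_0-e\in\Delta$ and the closed ray $z_0+[0,\infty)e$ is transverse to the immersed curve $X$. For nearby lines and nearby points of $G$, the parallel ray misses $\ol\Delta$ by convexity, and it crosses the curve a bounded number of times. A small displacement avoids the multiple points. Compactness now gives a uniform bound $d$ for the order. In particular $|W_k|\leq d$ on almost all these lines.

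\smallskip
{\em Conditions (a) and (c).} For almost every $p$, the sequence $(W_k(p,a))$ is thus a power sum for almost every $a\in E_p$. Apply Lemma~\ref{lem-sums} in the variable $a$. Off a discrete set the order is constant, and it bounds $|W_k(p,\cdot)|$ on all of $E_p\cap\cx$. Lemma~\ref{lem-inner} gives (c) and the boundedness of $\phi_k$.

For a polynomial $F=\sum c_kx^k$, put $W[F]=\sum c_kW_k=\sum_jm_jF(x_j)$. With $\beta_j=m_j\partial_ax_j$, we have almost everywhere
\begin{equation}\label{eq-derivs}
\begin{split}
\partial_aW[F]&=\sum_j\beta_jF'(x_j),\\
\partial_a^2W[F]&=\sum_j\Big(\frac{\beta_j^2}{m_j}F''(x_j)+(\partial_a\beta_j)F'(x_j)\Big).
\end{split}
\end{equation}
By uniqueness of power sums, these $x_j$ are the roots found along the line. The first formula gives $\phi_k=\sum\beta_jx_j^k$, and (a) follows by continuity.

\smallskip
{\em Condition (b).} We first show that both derivatives in \eqref{eq-derivs} are continuous across simple points. For almost every line near the given one, the difference between $W_k$ and the Cauchy integral of $f^k$ is holomorphic on $\cx\setminus\ol\Delta$ and uniformly bounded. Near $\infty$, where $W_k=0$, it depends continuously on the line. By Vitali's theorem, it agrees almost everywhere with a jointly continuous function.

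Near a simple point, $\pi(M)$ is an embedded hypersurface. It follows that $W_k(p,a)$ is jointly continuous up to each side of it, and holomorphic in $a$. The jump $f^k$ is independent of $a$. Cauchy's formula in $a$ now proves the asserted continuity.

Suppose that there are $l$ sheets on one side. The determinant of $(W_{i+j})_{0\leq i,j<l}$ is $\prod m_j$ times the discriminant of $\Pi$. It is continuous up to $X$, and nonzero at almost every point of $X$. The coefficients of $\Pi$ solve a linear system with this matrix. So near almost every simple point, the roots on each side are distinct and continuous up to $X$. On $X$ the jump relation reads
\[
\sum_jm_j^+\delta_{x_j^+}-\sum_jm_j^-\delta_{x_j^-}=\delta_f.
\]
The sheets that stay away from $f$ therefore match in pairs and continue holomorphically across $X$. Label them by $j\geq1$. On each side there is at most one further sheet $x_0^\pm$. It equals $f$ on $X$, and $m_0^+-m_0^-=1$, where an absent sheet has multiplicity zero.

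By Hermite interpolation, the coefficients in \eqref{eq-derivs} extend continuously to $X$ from each side, and they agree there. If one of $x_0^\pm$ is absent, the coefficient $\beta_0$ of the other vanishes on $X$. If both are present, then on $X$
\[
\beta_0^+=\beta_0^-,\qquad(\beta_0^+)^2/m_0^+=(\beta_0^-)^2/m_0^-,
\]
and again $\beta_0^\pm=0$. For $j\geq1$, $\beta_j$ is continuous across $X$.

It remains to match $B_j=\partial_{\bar z}\beta_j$. By Proposition~\ref{prop-W}(ii), $\partial_{\bar z}^2\phi_k$ is, off $\ol\Delta$, a fixed nonzero multiple of the slice of $f^k\,df\wedge dz\wedge dw|_M$. This slice has a $\mathcal C^1$ density on $X$. Hence $\partial_{\bar z}\phi_k=\sum B_jx_j^k$ is continuous up to each side, with jump $f^k\vartheta$. Here $\vartheta$ is independent of $k$, and vanishes exactly where $df\wedge dz\wedge dw|_M$ does. Interpolation gives $B_j^+=B_j^-$ on $X$ for $j\geq1$. By Morera's theorem, $B_j$ and $\beta_j-\bar zB_j$ are holomorphic across $X$. This proves (b).

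Proposition~\ref{prop-plane} yields $\phi_0=0$. So $\vartheta=0$ at simple points, and the assertion follows by continuity along $M_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-chain}]
If $\Gamma$ bounds a holomorphic chain, then almost every slice of $\Gamma$ bounds a holomorphic $1$-chain, and so satisfies the moment condition. By continuity, every transverse slice does.

For the converse, it suffices by \cite{HL75} to show that $\Gamma$ is maximally complex. First let $n=2$ and $M=\Gamma$. For each $\pi$ as in Lemma~\ref{lem-generic}, all powers of each coordinate function of $\cx^N$ are admissible. Suppose that $T_xM$ spans a complex space of dimension $3$. Choose a hyperplane $\{\xi=b\}$ through $x$ that meets $D$ and is transverse to $M$ at $x$. Choose a generic linear function $z$ whose real part strictly separates $x$ from $\ol D$. Then $df\wedge dz\wedge d\xi\neq0$ on $T_xM$ for some coordinate function $f$.

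Put $\pi=(z,\xi)$ and $\ell=\{w=b\}$. For every nearby pair $(\pi,\ell)$, the curve $M_\ell$ contains a point near $x$. That point lies outside $\pi^{-1}(\ol{D}_\pi)$, and $df\wedge dz\wedge dw|_M\neq0$ there. This contradicts Proposition~\ref{prop-three}. So each $T_xM$ has complex span of dimension $2$, which is maximal complexity.

Now let $n>2$. Suppose that the largest complex subspace of some $T_x\Gamma$ has dimension at most $n-2$. A generic plane $\Lambda$ of codimension $n-2$ through $x$ is transverse to $\Gamma$ at $x$, and its direction meets that subspace only in $0$. We may choose $\Lambda$ to meet $D$. After a small perturbation, $\Lambda$ is transverse to all of $\Gamma$, and the $3$-manifold $\Gamma\cap\Lambda$ is totally real at some point. A hyperplane of $\Lambda$ that is tangent to $D\cap\Lambda$ and transverse to $\Gamma\cap\Lambda$ is tangent to $D$ and transverse to $\Gamma$. The case $n=2$, applied in $\Lambda$, gives a contradiction.
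\end{proof}

\subsection{Proof of Theorem~\ref{thm-function}}
We show that $\gamma=f\,\dbar\mathbf 1_\Omega$ is $\dbar$-closed, i.e., that $f$ is CR. This part of the argument does not use the connectedness of $\Omega$ or of $b\Omega$.

Let $n=2$ and $M=b\Omega$. After a linear change of coordinates, we may take $\pi$ to be the identity. On a transverse tangent line, the Cauchy integral of $f^k$ vanishes outside $\ol\Omega$. So all powers of $f$ are admissible, and $W_k=0$ outside $\ol\Omega$. On almost every line meeting $D$, the jump formula shows that $W_k$ has nontangential limits $f^k$ on $b\Omega$ from inside. Each component of $\ell\cap\Omega\setminus\ol D$ has a boundary arc in $b\Omega$. Hence $W_k=W_1^k$ there, and \eqref{eq-sup} gives $|W_1|\leq1$. By Lemma~\ref{lem-inner}, on almost every line $\Phi_1$ is bounded and tends to zero almost everywhere on $b\Delta$.

Let $p_0\in b\Omega$, and suppose that $\ell(p_0,a_0)$ is transverse and meets $D$. For $p$ near $p_0$ and $a$ in a small fixed disc about $a_0$, the slices $\ell(p,a)\cap\Omega$ have uniformly $\mathcal C^1$ boundaries. On almost every such slice, $W_1$ is bounded by $1$ near $p_0$ and has boundary values $f$. The harmonic measure at $p$ concentrates at $p_0$ as $p\to p_0$, uniformly in $a$. Thus $W_1(p,\cdot)\to f(p_0)$ uniformly on the disc, as $p\to p_0$ in $\Omega$ outside a fixed null set. By Cauchy's estimate, $\Phi_1(p,a_0)\to0$. So on almost every line, $\Phi_1$ tends to zero at $X$.

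Proposition~\ref{prop-plane} now applies with the single sheet $x\equiv1$ and with $\phi_k=\Phi_1$ for all $k$. It gives $\Phi_1=0$ almost everywhere on $\mathcal U$. By Proposition~\ref{prop-W}(ii), $g=0$ outside $\ol D$. Since $g$ is supported on $b\Omega$, we conclude that $\dbar\gamma=0$.

For $n>2$, apply this in each complex $2$-plane that meets $D$ and is transverse to $b\Omega$. For almost every $2$-dimensional linear subspace $\Lambda$, almost all translates of $\Lambda$ are transverse. By Fubini's theorem, the component of $\dbar\gamma$ along $\Lambda$ vanishes on the open set $D+\Lambda$. Every point has a neighborhood contained in $D+\Lambda$ for an open set of subspaces $\Lambda$, and the bivectors of these subspaces span $\bigwedge^2\cx^n$. So again $\dbar\gamma=0$.

Finally, a continuous CR function on the connected $\mathcal C^1$ boundary of a bounded domain in $\cx^n$, $n\geq2$, extends continuously to a holomorphic function in the domain. This is the Bochner--Hartogs theorem (see \cite{HL75,Kyt95}), and it completes the proof.\qed

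\end{document}
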